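\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\even}{\mathrm{even}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{A short proof of the Friedlander--Suslin theorem\\ over a noetherian base ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van der Kallen has shown that $H^*(G,A)$ is a finitely generated $k$-algebra
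whenever a finite flat group scheme $G$ over a noetherian commutative ring $k$
acts on a finitely generated commutative $k$-algebra $A$. We give a short proof,
which assumes neither the theorem of Evens for constant groups nor that of
Friedlander and Suslin over a field. In characteristic $p$ we write down a
projective resolution of the trivial module, using the enveloping algebra of
$\mathfrak{sl}_n$ and the Steinberg module. Finite generation then follows from
Noether's theorem on invariants. A Bockstein argument gives the general case.
\end{abstract}

\section{Introduction}

Everything will be deduced from the following statement in characteristic $p$.

\begin{theorem}\label{charp}
Let $p$ be a prime, $k$ a noetherian commutative $\F_p$-algebra, and $G$ a finite
flat group scheme over $k$ whose coordinate ring is $k$-free. There are a
polynomial ring $S$ over $k$ in finitely many variables of degree two, a linear
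action of $G$ on $S$, and a homomorphism of graded $k$-algebras
\[
\theta\colon S^G\longrightarrow H^{\even}(G,k)
\]
with the following property. If $G$ acts rationally on a finitely generated
commutative $k$-algebra $A$, and $M$ is a finite $A$-module with compatible
$G$-action, then $H^*(G,M)$ is a finite module over $A^G\otimes_kS^G$.
\end{theorem}

\begin{remark}
The map $\theta$ is explicit. We construct a projective resolution of $k$ on
which the elements of $S^G$ act as chain maps.
\end{remark}

\begin{theorem}[van der Kallen \cite{vdK}]\label{CFG}
Suppose that a finite flat group scheme $G$ over a noetherian commutative ring
$k$ acts rationally on a finitely generated commutative $k$-algebra $A$. Then
$H^*(G,A)$ is finitely generated as a $k$-algebra.
\end{theorem}

The same proof yields the version for modules.

\begin{corollary}\label{modules}
In this situation $H^*(G,M)$ is finite over $H^*(G,A)$ for every finite
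$A$-module $M$ with compatible $G$-action.
\end{corollary}

\begin{remark}
For constant $G$ these results are due to Evens \cite{Evens}, and over a field
to Friedlander and Suslin \cite{FS}. Both cases are reproved here. Our argument
does not distinguish between connected and \'etale group schemes.
\end{remark}

\section{Discussion}

The proof in \cite{vdK} bounds the torsion in $H^*(G,A)$ and then applies
\cite[Theorem~10.5]{GoodG}, a finite generation criterion for Chevalley groups.
That criterion depends on \cite{FS}, on the universal classes of Touz\'e
\cite{Touze}, and on the analysis of Grosshans filtrations in
\cite{TvdK,FvdK,GoodG}; see \cite{GP} for a survey. The simplest earlier proof
known to us is Lau's \cite[\S6]{Lau}. It obtains the torsion bound from a trace
map, and then applies the same criterion. We use none of the results behind that
criterion. What we quote is the textbook material listed in the next section.

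Several of our ideas are borrowed. Lemma~\ref{torsion} and its proof are Lau's.
The lifting of powers in Lemma~\ref{lift}, and its use to pass from
characteristic $p$ to a general base, follow \cite{BH,FvdK,GoodG}. The complex
$K$ below is an instance of the standard construction of cohomology operators
over a complete intersection \cite{Gulliksen,Eisenbud,AB}, applied to a
restricted enveloping algebra. For such algebras a resolution of this shape goes
back to May \cite{May}, and finiteness over a symmetric algebra to Friedlander
and Parshall \cite{FP}. Equivariant versions of the construction appear in
Negron's work on Drinfeld doubles \cite{Negron}. The endomorphisms of Steinberg
modules were used by Haboush \cite{Haboush} to prove geometric reductivity.

The step we have not found in the literature is to run this construction with
coefficients in $\End(\St)$. Then $K$ becomes a resolution of the trivial module
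for the whole of $\SL_n$, and its terms are projective over every finite group
scheme for which the defining representation is projective.

\section{Conventions}

We write $k[G]$ for the coordinate ring and $kG$ for the dual Hopf algebra. Both
are finite projective $k$-modules. So $G$-modules are the same as $kG$-modules,
and $H^*(G,X)=\Ext^*_{kG}(k,X)$. Cup products are graded commutative, and cup
product with an element of $H^{\even}(G,k)$ agrees with the Yoneda product
\cite[\S3.2]{Benson}. The \emph{tensor identity} says that $kG\otimes_kX$ is
$kG$-free for every $k$-free $G$-module $X$. An action on an algebra is
\emph{rational} if it makes the algebra a $G$-module with equivariant
multiplication and unit. A module is \emph{finite} if it is finitely generated.

Put $\F=\F_p$. Unadorned tensor products are over $\F$. For an $\F$-algebra $U$
with augmentation $\varepsilon$ and a left $U$-module $Y$, let $C(U,Y)$ be the
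bar complex computing $\Tor^U_*(\F,Y)$. Thus $C_j(U,Y)=U^{\otimes j}\otimes Y$ and
\begin{align*}
b(a_1|\cdots|a_j|y)={}&\varepsilon(a_1)(a_2|\cdots|a_j|y)
+\sum_{i=1}^{j-1}(-1)^i(a_1|\cdots|a_ia_{i+1}|\cdots|a_j|y)\\
&+(-1)^j(a_1|\cdots|a_{j-1}|a_jy).
\end{align*}

We need four classical facts. In (C) and (D) we take $n\ge2$, the group $\SL_n$
is over $\F$, and $\g$ is its Lie algebra.

\begin{itemize}
\item[(A)] \emph{Noether's theorem.} With $k,G,A$ as in Theorem~\ref{CFG}, $A$ is
integral over $A^G$ \cite[V, Th\'eor\`eme~4.1]{SGA3}. Hence $A$ is finite over
$A^G$, and $A^G$ is a finitely generated $k$-algebra by the Artin--Tate lemma.

\item[(B)] \emph{Lie algebra homology.} For a Lie algebra $\mathfrak a$ over $\F$
and an $\mathfrak a$-module $Y$, the map
\[
x_1\wedge\cdots\wedge x_j\otimes y\longmapsto
\sum_\sigma\sgn(\sigma)\,(x_{\sigma(1)}|\cdots|x_{\sigma(j)}|y)
\]
is an injective quasi-isomorphism from the Chevalley--Eilenberg complex
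$\Lambda(\mathfrak a)\otimes Y$ to $C(U(\mathfrak a),Y)$
\cite[XIII, \S7]{CE}, \cite[Theorem~3.3.2]{Loday}.

\item[(C)] \emph{The $p$-centre.} The map $x\mapsto x^p-x^{[p]}$ from $\g$ to
$U=U(\g)$ is $p$-semilinear with central values. Its image $V$ generates a
subalgebra $Z\cong\Sym(V)$ over which $U$ is free. The quotient $u=U/VU$ is the
restricted enveloping algebra \cite[V.7]{Jacobson}. It is a Hopf algebra, and its
modules are those of the first Frobenius kernel of $\SL_n$
\cite[I~9.6]{Jantzen}. The adjoint action of $\SL_n$ on $U$ preserves $V$, since
it respects $p$-th powers and the $[p]$-map.

\item[(D)] \emph{The Steinberg module.} Let $\rho$ be the sum of the fundamental
weights and $\lambda=(p-1)\rho$. The simple $\SL_n$-module $\St=L(\lambda)$ is
self-dual and equals the Weyl module of highest weight $\lambda$. As a $u$-module
it is absolutely simple and projective \cite[II~3.18, 3.19, 10.2]{Jantzen}. Being
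a Weyl module, it has a nonzero map to every $\SL_n$-module in which $\lambda$ is
a maximal weight \cite[II~2.13]{Jantzen}.
\end{itemize}

\section{Proofs}

\paragraph{Proof of Theorem~\ref{CFG} and Corollary~\ref{modules} assuming
Theorem~\ref{charp}.}
Cohomology commutes with localization of $k$, and finite generation can be checked
on a finite cover of $\Spec k$ by principal open sets. So let $k[G]$ be free of
rank $d\ge1$. Put $B=H^{\even}(G,A)$.

\begin{lemma}\label{torsion}
For every $G$-module $X$ we have $d\cdot H^{>0}(G,X)=0$.
\end{lemma}

\begin{proof}
The trace form $k[G]\to k$ of the finite free algebra $k[G]$ is a map of
$G$-modules, because translations are algebra automorphisms. It sends $1$ to $d$.
Hence multiplication by $d$ on $X$ factors through $X\otimes_kk[G]$, which has no
higher cohomology \cite[I~4.7]{Jantzen}.
\end{proof}

\begin{lemma}\label{lift}
For every prime $p$, each homogeneous $x\in H^{\even}(G,A/pA)$ has a positive
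power in the image of $B$.
\end{lemma}

\begin{proof}
For $a\ge1$ the kernel of $A/p^{a+1}A\to A/p^aA$ has square zero and is killed by
$p$. The associated connecting map is therefore a derivation that kills $p$-th
powers of classes of even degree. By induction, for each $a$ some power of $x$
lifts to $H^*(G,A/p^aA)$.

Let $p^e$ be the largest power of $p$ dividing $d$. As $A$ is noetherian, we can
choose $c\ge1$ so that $p^cA$ has no $p$-torsion. Let
$z\in H^*(G,A/p^{c+e}A)$ lift a power of $x$. Its coboundary
$\delta z\in H^{>0}(G,p^{c+e}A)$ is killed by $p^{c+e}$ and by $d$, hence by
$p^e$. Under the isomorphism $p^e\colon p^cA\to p^{c+e}A$, the inclusion
$p^{c+e}A\subseteq p^cA$ becomes multiplication by $p^e$. So $\delta z$ maps to
zero in $H^*(G,p^cA)$. This says that the image of $z$ in $H^*(G,A/p^cA)$ lifts
to $B$.
\end{proof}

We claim that $H^*(G,M)$ is a noetherian $B$-module for every finite $A$-module
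$M$ with compatible $G$-action.

First suppose $pM=0$ for a prime $p$. The Hochschild complex of $M$ is the same
over $k$ and over $k/pk$. By Theorem~\ref{charp} and (A), $H^*(G,M)$ is finite
over a subalgebra of $H^{\even}(G,A/pA)$ generated by finitely many homogeneous
elements. Lift a power of each of them to $B$. Then $H^*(G,M)$ is finite over the
noetherian $k$-algebra generated by these lifts, so it is noetherian over $B$.
By long exact sequences the claim follows whenever $dM=0$.

For general $M$, the claim thus holds for $M'=\ker(d\colon M\to M)$ and for
$M''=M/dM$. Consider the $B$-linear map
\[
\alpha\colon H^{>0}(G,M)\longrightarrow H^{>0}(G,dM)
\]
induced by $d\colon M\to dM$. Its kernel lies in the image of $H^*(G,M')$. By
Lemma~\ref{torsion} its image maps to zero in $H^*(G,M)$, and so lies in the image
of the connecting map from $H^*(G,M'')$. Hence $H^{>0}(G,M)$ is noetherian. The
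quotient $M^G$ of $H^*(G,M)$ is noetherian by (A). This proves the claim, and with
it the corollary.

Now take $M=A$. Then $B$ is a noetherian graded ring, so it is finitely generated
over its degree zero part $A^G$, and hence over $k$. Finally $H^*(G,A)$ is finite
over $B$. \qed

\paragraph{Proof of Theorem~\ref{charp}.}
If $k[G]$ has rank one, then $G$ is trivial and we take $S=k$. So let the rank be
$d\ge2$, put $n=d^2$, and let $W=\F^n$ be the defining representation of $\SL_n$.
The $G$-module $kG\otimes_k(kG)^*$ is $k$-free of rank $n$ and has trivial
determinant. A choice of basis gives a homomorphism $G\to\SL_{n,k}$. Through it
$k\otimes X$ becomes a $G$-module for each $\SL_n$-module $X$, and
$k\otimes W=kG\otimes_k(kG)^*$. Put
\[
N=\End_\F(\St)=\St\otimes\St^*.
\]

\begin{lemma}\label{proj}
For every $\SL_n$-module $X$, the $kG$-module $k\otimes X\otimes N$ is projective.
\end{lemma}

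\begin{proof}
By the tensor identity it is enough to show that $\St$ is a direct summand of an
$\SL_n$-module of the form $W\otimes X'$. Let $\omega$ be the highest weight of
$W$. Then $\lambda-\omega$ is dominant, and we take
$Y=W\otimes L(\lambda-\omega)$. Both $Y$ and $Y^*$ have highest weight $\lambda$,
with multiplicity one; for $Y^*$ use that $-w_0\lambda=\lambda$, where $w_0$ is
the longest element of the Weyl group. By (D) there are nonzero maps $\St\to Y$
and $\St\to Y^*$. As $\St$ is simple and self-dual, we get an injection
$\St\to Y$ and a surjection $Y\to\St$. Both are bijective on the weight spaces of
weight $\lambda$. So their composite is a nonzero endomorphism of $\St$, and thus
an automorphism.
\end{proof}

Let $U,V,Z,u$ be as in (C). For a $u$-module $Y$ and $v\in V$, define an operator
of degree $+1$ on $C(U,Y)$ by
\[
h_v(a_1|\cdots|a_j|y)=\sum_{i=0}^j(-1)^i(a_1|\cdots|a_i|v|a_{i+1}|\cdots|a_j|y).
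\]
It is linear in $v$, and
\begin{equation}\label{relations}
h_v^2=0,\qquad bh_v+h_vb=0.
\end{equation}
Indeed, in $h_v^2$ each placement of the two letters $v$ occurs twice, with
opposite signs. In $bh_v$, the terms in which $v$ survives as a separate letter
cancel against $h_vb$. The remaining terms add up to
\[
\varepsilon(v)(a_1|\cdots|a_j|y)
+\sum_{i=1}^j(a_1|\cdots|a_iv-va_i|\cdots|a_j|y)-(a_1|\cdots|a_j|vy),
\]
which is zero because $v$ is central and acts as zero on $\F$ and on $Y$.
So $C(U,Y)$ is a differential graded module over the exterior algebra
$\Lambda=\Lambda(V)$, where $V$ has degree one and $\Lambda$ has zero differential.

Put $C=C(U,N)$. With the diagonal action this is a complex of $\SL_n$-modules,
and the map $V\otimes C\to C$ given by $h$ is equivariant.

\begin{lemma}\label{free}
The trace $N\to\F$ induces an isomorphism $H_0(C)\cong\F$, and the action map
$\Lambda\otimes H_0(C)\to H_*(C)$ is bijective.
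\end{lemma}

\begin{proof}
The dual of $H_0(C)=N/\g N$ is $\Hom_u(N,\F)\cong\End_u(\St)=\F$. This gives the
first assertion.

The action map $\Lambda\otimes H_0(C(U,Y))\to H_*(C(U,Y))$ is natural in the
$u$-module $Y$, and both sides commute with direct sums. As $\St$ is
$u$-projective, so is $N$, by the tensor identity for $u$. It therefore suffices
to treat $Y=u$. Since $u=U\otimes_Z\F$ and $U$ is $Z$-free, the inclusion
$C(Z,\F)\to C(U,u)$ is a quasi-isomorphism. The operators $h_v$ preserve the
subcomplex $C(Z,\F)$, and there $h_{v_1}\cdots h_{v_j}(1)$ is the
antisymmetrization of $(v_1|\cdots|v_j|1)$. Now apply (B) to the abelian Lie
algebra $V$, whose enveloping algebra is $Z$.
\end{proof}

We can now write down the resolution. Let $\Gamma=\bigoplus_{m\ge0}\Gamma^m$,
where $\Gamma^m$ is the dual of $\Sym^m(V^*)$ and has homological degree $2m$. The
algebra $\Sym(V^*)$ acts on $\Gamma$ by the transpose of multiplication. Choose
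dual bases $(v_i)$ of $V$ and $(\chi_i)$ of $V^*$, and put
\[
K=\Gamma\otimes C,\qquad D=1\otimes b+\sum_i\chi_i\otimes h_{v_i}.
\]
The operator $D$ has degree $-1$ and commutes with $\Sym(V^*)$. We have $D^2=0$,
by \eqref{relations} and because the $\chi_i$ commute while the $h_{v_i}$
anticommute. Moreover $D$ is $\SL_n$-equivariant, because the tensor
$\sum_i\chi_i\otimes v_i$ is invariant. Filter $K$ by the subcomplexes
$\Gamma^{\le m}\otimes C$. This filtration is finite in each degree, and the
associated graded complex is $(\Gamma\otimes C,\,1\otimes b)$.

\begin{lemma}\label{resolution}
With the augmentation $\tr\colon K_0=N\to\F$, the complex $K$ is a resolution of
the trivial $\SL_n$-module.
\end{lemma}

\begin{proof}
The augmentation is equivariant, and exactness is a question about vector spaces.
Choose $y\in N=C_0$ of trace one. By Lemma~\ref{free} the $\Lambda$-linear chain
map $\varphi\colon\Lambda\to C$ with $\varphi(1)=y$ is a quasi-isomorphism. Give
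$\Gamma\otimes\Lambda$ the differential $\sum_i\chi_i\otimes(v_i\wedge-)$ and the
filtration by $\Gamma^{\le m}\otimes\Lambda$. Then
$1\otimes\varphi\colon\Gamma\otimes\Lambda\to K$ is a filtered chain map. It is a
quasi-isomorphism on associated graded complexes, hence a quasi-isomorphism.
But $\Gamma\otimes\Lambda$ is the graded dual of the Koszul complex
$\Sym(V^*)\otimes\Lambda(V^*)$. Its homology is $\F$, in degree zero, and
$1\otimes\varphi$ sends the generator to $y$.
\end{proof}

By Lemmas \ref{proj} and \ref{resolution}, $P=k\otimes K$ is a projective
resolution of $k$ over $kG$. Put $S=k\otimes\Sym(V^*)$, with $V^*$ in degree two.
The action of $S$ on $P$ is equivariant. So an element $s\in S^G$ of degree $2m$
acts as a $kG$-linear chain map $P\to P$ that lowers degrees by $2m$. Let
$\theta(s)\in H^{2m}(G,k)$ be the class of $\tr\circ s$. By the definition of the
Yoneda product, $\theta$ is an algebra homomorphism, and precomposition with $s$
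on $\Hom_G(P,M)$ induces multiplication by $\theta(s)$ on $H^*(G,M)$.

Thus the ring $R=A^G\otimes_kS^G$ acts on the complex $\Hom_G(P,M)$, inducing its
given action on cohomology. By (A), $R$ is noetherian and $A\otimes_kS$ is finite
over $R$. Filter $\Hom_G(P,M)$ by letting the $m$-th step consist of the maps that
vanish on $k\otimes\Gamma^{<m}\otimes C$. An element of $R$ of degree $2a$ raises
the filtration by $a$. We obtain a convergent spectral sequence of $R$-modules
\[
E_1=\bigoplus_{m\ge0}H^*\bigl(\Hom_G(k\otimes\Gamma^m\otimes C,M)\bigr)
\ \Longrightarrow\ H^*(G,M),
\]
where the cohomology on the left is taken with respect to $b$.

By (B), the finite dimensional complex $C'=\Lambda(\g)\otimes N$ embeds
equivariantly and quasi-isomorphically in $C$. By Lemma~\ref{proj}, each map
\[
k\otimes\Gamma^m\otimes C'\longrightarrow k\otimes\Gamma^m\otimes C
\]
is then a quasi-isomorphism between bounded below complexes of projective
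$kG$-modules, and hence a homotopy equivalence. Restriction along these maps is
$R$-linear. It identifies $E_1$ with the cohomology of the complex of $R$-modules
\[
\bigoplus_{m\ge0}\Hom_G(k\otimes\Gamma^m\otimes C',M)
=\bigl(M\otimes_kS\otimes (C')^*\bigr)^G .
\]
The right hand side is an $R$-submodule of the finite $R$-module
$M\otimes_kS\otimes(C')^*$. So $E_1$ is finite over $R$, and so is its subquotient
$E_\infty$. The filtration of each $H^i(G,M)$ is finite, so lifts of homogeneous
generators of $E_\infty$ generate $H^*(G,M)$ over $R$. \qed

\begin{remark}
The complex $K$ depends only on $p$ and $n$. The map
$1\otimes\tr\colon\Gamma^m\otimes C_0\to\Gamma^m$, extended by zero to the other
summands of $K_{2m}$, is an equivariant cocycle. It defines a class in
$H^{2m}(\SL_n,\Gamma^m)$, where $\Gamma^m$ is the $m$-th divided power of the
Frobenius twist $V\cong\g^{(1)}$. These classes have the same form as Touz\'e's
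\cite{Touze}, but our proof needs no comparison with them. We make no claim to
reprove the finite generation theorem for reductive groups of \cite{TvdK}.
\end{remark}

\end{document}
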